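\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\lra}{\longrightarrow}

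\title[Framed and $r$-Spin moduli spaces beyond the stable range]{Homology of the moduli spaces of framed and $r$-Spin surfaces beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate the rational homology of the framed mapping class group of a surface of genus $g$ with one boundary component in all degrees up to $4g/5-4$. In the same range we determine how the rational cohomology of the moduli space of $r$-Spin surfaces differs from that of the moduli space of oriented surfaces. The stable range ends near $2g/3$.

In these degrees the framed mapping class group has one class in each odd degree from $(2g-1)/3$ on, and at most one class of positive even degree. A component of the $r$-Spin moduli space has new cohomology only if $3$ divides $r$. The new classes then form a free module of rank one over the Miller--Morita--Mumford classes, unless $g \equiv 2$ mod $3$, when there are none.
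\end{abstract}
\maketitle

\section{Introduction and statement of results}

The theorems of Harer \cite{Harer} and of Madsen and Weiss \cite{MW} describe the homology of the moduli space of oriented surfaces of genus $g$ in a stable range, now known to reach degree about $2g/3$. Randal-Williams \cite{RW} proved analogues of both for framed and $r$-Spin surfaces. Rationally they say that in degrees $6* \leq 2g-8$ the framed mapping class group is acyclic, and each component of the $r$-Spin moduli space has the homology of the oriented moduli space. For $r=2$ the stable range was improved by Sierra \cite{Sierra}, and the comparison with oriented surfaces holds up to degree about $g$ as a consequence of Gaifullin's work on the Torelli group \cite{Gai}. That work does not cover $r>2$ or framings, as the Torelli group does not preserve these structures.

Galatius, Kupers and Randal-Williams \cite{GKRW} discovered that between degrees $2g/3$ and $4g/5$ the failure of rational stability for oriented surfaces is periodic, and asked what the periodic groups are. In this paper we find out what happens in that range for framed and $r$-Spin surfaces. Both rational statements above fail there, and we describe the failure completely.

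Write $\Sigma_{g,1}$ for an oriented surface of genus $g$ with one boundary component, $\Gamma_{g,1}$ for its mapping class group, and $H=H_1(\Sigma_{g,1};\bZ)$. The set $\Fr$ of homotopy classes of framings of $\Sigma_{g,1}$, with a fixed extendable boundary condition, is an $H$-torsor. The set of $r$-Spin structures is $\Spin^r=\Fr/rH$. By \cite[\S 2]{RW} the moduli spaces $\cM^{\fr}(\Sigma_{g,1})$ and $\cM^{\Spin^r}(\Sigma_{g,1})$ are the homotopy quotients of these sets by $\Gamma_{g,1}$. For $g \geq 2$ there is one orbit if $r$ is odd. For even $r$, and for framings, there are two, distinguished by the Arf invariant \cite[Theorem 2.9]{RW}.

\subsection{Moduli spaces of framed surfaces}
The framed mapping class group $\Gamma^{\fr}(\Sigma_{g,1};\xi)$ is the stabiliser of $\xi \in \Fr$. It has infinite index in $\Gamma_{g,1}$ for $g \geq 2$.

\begin{thm}\label{thm:Framed}
Let $\xi$ be any framing and $5d \leq 4g-20$. Then $H_d(\Gamma^{\fr}(\Sigma_{g,1};\xi);\bQ)$ is one-dimensional if
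\begin{enumerate}[(i)]
\item $d=0$, or
\item $d$ is odd and $3d \geq 2g-1$, or
\item $d = 2\lfloor g/3 \rfloor$ and $g \not\equiv 2$ mod $3$,
\end{enumerate}
and is zero otherwise.
\end{thm}

\subsection{Moduli spaces of $r$-Spin surfaces}
Write $\cM^+(F)$ for the moduli space of oriented surfaces of type $F$, and $\kappa_i$ for the Miller--Morita--Mumford class of degree $2i$.

\begin{thm}\label{thm:Spin}
Let $r \geq 2$, and let $F$ be either $\Sigma_{g,1}$, or the closed surface $\Sigma_g$ with $r \mid 2g-2$. Let $\cM_0$ be a path component of $\cM^{\Spin^r}(F)$. The following hold in degrees $5* \leq 4g-20$.
\begin{enumerate}[(i)]
\item If $3 \nmid r$, or $g \equiv 2$ mod $3$, then $H^*(\cM^+(F);\bQ) \to H^*(\cM_0;\bQ)$ is an isomorphism.
\item Otherwise there is a class $W$ of degree $2\lfloor g/3 \rfloor$, pulled back from $\cM^{\Spin^3}(F)$, such that
$$H^*(\cM_0;\bQ) \cong H^*(\cM^+(F);\bQ) \oplus \bQ[\kappa_1,\kappa_2,\ldots]\cdot W,$$
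the second summand being a free module.
\end{enumerate}
\end{thm}

For closed surfaces $W$ has degree $2(g-1)/3$, which is the degree of Witten's 3-Spin class. We expect the two to be proportional modulo classes from $\cM^+$, but we neither prove nor use this.

\subsection{Guide}
In \S\ref{sec:Arcs} we prove that several arc complexes are highly acyclic, starting from theorems of Harer, of \cite{GKRW} and of Minahan \cite{Minahan}. In \S\ref{sec:Coeff} we decompose the functions on $\Spin^r$ into characters of $H$. We show that the characters of order $m$ contribute a summand of a Hochschild homology of the algebra of oriented surfaces, twisted by $\zeta^{\mathrm{genus}}$, where $\zeta$ is the square of a primitive $m$th root of unity. The argument with transvections used there is Gaifullin's, adapted to twisted coefficients. Ordinary stabilisation adds genus one and secondary stabilisation adds genus three. So the twisted homology survives stably only if $\zeta=1$, which accounts for the Arf invariant, and in our range only if $\zeta^3=1$, which accounts for $W$.

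To evaluate the Hochschild homology we need the secondary stable homology of oriented surfaces, with coefficients in symmetric powers of $H$. We calculate it in \S\ref{sec:Oriented}, using the tautological relations of \cite{PP, Pixton, PPZ} for the lower bound. The two theorems are proved in \S\ref{sec:Proofs}.

\section{Arcs and modules}\label{sec:Arcs}

From now on homology has complex coefficients and tensor products are derived.

\subsection{The algebra of surfaces}
Our surfaces are compact, connected and oriented, and have an \emph{outer} boundary component identified with the boundary of a rectangle. Let $R(b)$ be the chains on the mapping class groupoid of such surfaces with $b$ further \emph{inner} boundary circles, numbered and parametrised. It is bigraded by genus and homological degree $(g,d)$. Gluing side by side makes $R=R(0)$ an $E_2$-algebra \cite[\S 3]{GKRW} and $R(b)$ a right $R$-module.

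Modules over an $E_2$-algebra are naturally bimodules, and the two actions agree on homology. They form a monoidal category, and base change along an $E_2$-map is monoidal \cite[\S\S 4.8.5, 7.1.2]{Lurie}. For a module $M$ made of surfaces the second action is gluing along another interval of the outer boundary, as one sees by writing $M = M \otimes_R R$. For $a \in H_*(R)$ we write $M/a = M \otimes_R R/a$ for the cone of $a$, and $M/(a,b,\ldots)$ for an iterated cone.

The \emph{excess} of the bidegree $(g,d)$ is $3d-2g$. Let $\sigma \in H_{1,0}(R)$ be the class of a point, and choose $\lambda \in H_{3,2}(R)$ with $\kappa_1(\lambda) \neq 0$. They have excess $-2$ and $0$.

\begin{thm}[{\cite[Theorems A and B, \S\S 2--3]{GKRW}}]\label{thm:GKRW}\mbox{}
\begin{enumerate}[(i)]
\item $H_*(R/\sigma)$ vanishes in negative excess, and is $\bC[\lambda]$ in excess zero.
\item $H_{g,d}(R/(\sigma,\lambda))=0$ for $5d<4g$.
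\item The $E_2$-homology of $R$ vanishes for $d<g-1$. The \emph{splitting poset}, of arcs from the top to the bottom of $\Sigma_{g,1}$ which cut it into two parts of positive genus, is $(g-3)$-connected.
\end{enumerate}
\end{thm}

\begin{defn}
For a module $M$ we put
$$\cH(M) = H_*(M)[\lambda^{-1}], \qquad \cS(M) = \cH(M/\sigma),$$
and call $\cS(M)$ its \emph{secondary stable homology}. We abbreviate $\cH=\cH(R)$ and $\cS=\cS(R)$. A single subscript on such a group indicates excess.
\end{defn}

The \emph{cells} of a module $M$ concentrated in genus $\geq 0$ are the elements of a basis of $H_*(M \otimes_R \bC)$. A minimal resolution filters $M$ by free modules on its cells.

\subsection{Separating arcs}
For a space $Y$ write $\nu(Y) \geq n$ if $\widetilde{H}_i(Y)=0$ for $i \leq n-2$, so that $\nu(\emptyset)=0$. Call a map an \emph{$n$-equivalence} if its cone has no reduced homology below degree $n$. Then $\nu \geq n$ holds for its source if and only if it holds for its target.

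Let $E$ be a union of products of simplices in a product of two complexes, and $E_\tau$ its fibre over a simplex $\tau$ of the first. Filtering by skeleta shows that the first projection is an $n$-equivalence if $\dim \tau + \nu(E_\tau) \geq n$ for all $\tau$. Suppose that the first complex is a poset $P$ of finite height, and that $E_\tau=E_u$ depends only on the largest vertex $u$ of $\tau$. Then filtering by height shows that it is enough to have $\nu(P_{<u})+\nu(E_u) \geq n$ for all $u$.

Let $S$ be a surface of genus $g$ whose inner circles are coloured red and blue. Consider arcs from the middle of the top edge to the middle of the bottom edge which cut $S$ into a left part containing the red circles and a right part containing the blue ones. Either part may be a disc. Their isotopy classes form a poset $\cU(S)$, where $u \leq u'$ if $u$ can be drawn to the left of $u'$. If there are no red circles it has a least element, whose complement we call $\cU^\circ(S)$. If $S$ has just one inner circle, let $\cQ(S)$ be the poset of closed curves which separate the two boundary components and have positive genus on both sides, larger curves being further out.

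\begin{lem}\label{lem:Posets}
We have $\nu(\cU^\circ(S)) \geq g$, $\nu(\cU(S)) \geq g+1$ and $\nu(\cQ(S)) \geq g-1$.
\end{lem}
\begin{proof}
We prove the first two claims in turn, by induction on $-\chi(S)$. If there are no blue circles then $\cU(S)$ has a greatest element and both are clear. Otherwise choose a point on a blue circle and a point on the right edge. Let $\cT(S)$ be the complex of systems of arcs joining these points and having connected complement. Harer proved that $\nu(\cT(S)) \geq 2g+1$; see \cite[Theorem 1.4]{Harer} and \cite[Theorem 4.8]{Wahl}.

Let $P=\cU^\circ(S)$, and let $E \subset P \times \cT(S)$ consist of the pairs in which the arc system lies to the right of the chain. If $u$ has left genus $h$ then $P_{<u}$ is a splitting poset, so
$$\nu(P_{<u})+\nu(E_u) \geq (h-1)+2(g-h)+1 \geq g.$$
Over a simplex $\tau$ of $\cT(S)$ the fibre is $\cU^\circ(S_\tau)$, where $S_\tau$ is $S$ cut along $\tau$, with any new inner circles coloured blue. The first cut does not lower the genus, so $S_\tau$ has genus at least $g-\dim\tau$. Thus both projections are $g$-equivalences, and $\nu(P) \geq g$. For $P=\cU(S)$ the same argument applies with each estimate improved by one, as $\nu(P_{<u}) \geq h$ by the mirror image of the first claim.

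For the last claim we induct on $g$. Colour the inner circle blue, and let $\cU' \subset \cU^\circ(S)$ consist of the arcs of left genus less than $g$. This inclusion cones off splitting posets of genus $g$, so $\nu(\cU') \geq g-1$. Let $E \subset \cQ(S) \times \cU'$ consist of the disjoint pairs. Its fibres over $\cU'$ have greatest elements. Let $\gamma \in \cQ(S)$, and let the part $S'$ of $S$ outside $\gamma$ have genus $h$. Then $E_\gamma=\cU^\circ(S')$, and $\nu(\cQ(S)_{<\gamma})+\nu(E_\gamma) \geq (g-h-1)+h$, as required.
\end{proof}

\begin{cor}\label{cor:Kunneth}
The cells of the modules $\bC$ and $R(b)$ have $d \geq g$. The cone of the gluing map $R(a) \otimes_R R(b) \to R(a+b)$ has homology only for $d>g$.
\end{cor}
\begin{proof}
The homotopy quotient of $\cU(S)$ by the mapping class group is the genus $g$ part of the bar construction $R(a) \otimes_R R(b)$. In the same way the pair $(\cU(S),\cU^\circ(S))$ computes $\bC \otimes_R R(b)$, and the double suspension of the splitting poset computes $\bC \otimes_R \bC$.
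\end{proof}

Filtering by genus, it follows that a module whose homology lies in excess $\geq n$, or in the region $d \geq g$, has its cells there too.

\subsection{Homologous arcs}
Let $g \geq 2$ and let $c \in H$ be primitive. Let $\cC(c)$ be the complex of systems of disjoint closed curves on $\Sigma_{g,1}$ each representing $c$. Let $\cA(c)$ be the analogous complex of arcs between two fixed points of the top edge. Disjoint homologous arcs have intersection number zero, so they occur in the same order at both ends. Hence a $p$-simplex of $\cA(c)$ cuts the surface into $p$ strips, each of positive genus with one boundary component, and a \emph{main piece} with two boundary components. Let $\cA'(c)$ be the subcomplex where the main piece has positive genus.

\begin{prop}\label{prop:Homologous}
Each of $\cC(c)$, $\cA(c)$ and $\cA'(c)$ has $\nu \geq g-1$.
\end{prop}
\begin{proof}
Minahan \cite{Minahan} proved that the analogue of $\cC(c)$ for the closed surface is $(g-3)$-acyclic. Capping the boundary gives a simplicial map to that complex whose fibres are trees \cite[Theorem 7.2]{KLS}, so $\nu(\cC(c)) \geq g-1$.

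Let $E \subset \cC(c) \times \cA(c)$ consist of the disjoint pairs. Over a simplex of $\cA(c)$ the fibre is the poset of all curves separating the two boundary components of the main piece, which has a least element. Over a simplex of $\cC(c)$ it is $\cU(S)$, where $S$ is the complementary piece containing the boundary. For a vertex $S$ has genus $g-1$. Now consider the simplices having two given extreme curves, which cobound a subsurface $S'$ of genus $h$. They form a double suspension of $\cQ(S')$, which has no homology below degree $h$, and for them $\nu(\cU(S)) \geq g-h$. Filtering by $h$ shows that $E \to \cC(c)$ is a $g$-equivalence. So $\nu(\cA(c)) \geq g-1$.

Finally, $\cA(c)/\cA'(c)$ is a wedge of double suspensions of splitting posets of genus $g-1$, so the inclusion of $\cA'(c)$ is a $(g-1)$-equivalence.
\end{proof}

\section{Framings and $r$-Spin structures as coefficient systems}\label{sec:Coeff}

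Write $\Gamma=\Gamma_{g,1}$ and $G=\Sp_{2g}(\bZ)$, and let $\cI=\ker(\Gamma \to G)$ be the Torelli group. We normalise the action of $H$ on $\Fr$ so that winding numbers satisfy $w_{\xi+h}(\gamma)=w_\xi(\gamma)+\langle \gamma,h\rangle$. Recall that a Dehn twist acts by $T_\gamma \xi=\xi \pm w_\xi(\gamma)[\gamma]$, and that the winding numbers of two homologous curves cobounding a subsurface of genus $h$ differ by $2h$.

\subsection{Characters}
Let $\omega$ be a primitive $m$th root of unity. For $c \in H$ let $L_c$ be the line of functions $f \colon \Fr \to \bC$ with $f(\xi+h)=\omega^{\langle c,h\rangle}f(\xi)$. It depends only on $c$ modulo $m$. Let $\cL_m$ be the sum of these lines over the elements of order $m$ in $H/mH$. Then, as $\Gamma$-modules,
\begin{equation}\label{eq:Fourier}
\bC[\Spin^r]=\bigoplus_{m \mid r}\cL_m.
\end{equation}

\begin{defn}
Put $\Omega_m^n=\bigoplus_g C_*(\Gamma_{g,1};\cL_m \otimes \Sym^n H_\bC)$ and $\Omega_m=\bigoplus_n \Omega_m^n$.
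\end{defn}

A framing of a boundary connected sum is a framing of each summand. So $\Omega_1$ is an $E_2$-algebra with $\Omega_1^0=R$, and each $\Omega_m$ is a module over it.

Let $c$ be primitive. Write $G_c \leq G_{\bar c} \leq G$ for the stabilisers of $c$ and of its reduction modulo $m$. The proof of the next lemma follows Gaifullin \cite{Gai}, who treats $m=1$.

\begin{lem}\label{lem:Algebraic}
For $q \leq g-2$ the $G_{\bar c}$-module $V_q=H_q(\cI;L_c)$ is a sum of irreducible algebraic representations of $\Sp_{2g}$. It contains $\Sym^n H_\bC$ only if $n \leq q$.
\end{lem}
\begin{proof}
Let $y \in H$ be primitive and $t_y \in G$ its transvection. The spectral sequence for the action of $\cI$ on $\cC(y)$ filters $H_q(\cI;\cL_m)$ in $q+1$ steps, by subquotients of sums of homology groups of simplex stabilisers. On each such summand $t_y$ acts as the twist about a curve of the simplex. This twist commutes with the stabiliser, and its $m$th power acts trivially on $\cL_m$. Hence $(t_y^m-1)^{q+1}=0$ on $H_q(\cI;\cL_m)$. In the same way $(t_y-1)^{q+1}=0$ on the summand $V_q$ when $\langle c,y\rangle=0$.

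By Tavgen's theorem \cite{Tavgen}, $G$ is a product of finitely many cyclic groups generated by transvections. So every vector of $H_q(\cI;\cL_m)$ lies in a finite-dimensional subrepresentation. By \cite[Theorem 16.2]{BMS} this is algebraic on a subgroup of finite index, so the action is the product of an algebraic action and a commuting action with finite image. A power of a transvection which acts unipotently on $V_q$ is trivial in the second action on $V_q$. The $t_y^m$ generate the principal congruence subgroup of level $m$ \cite{Mennicke}, the $t_y$ with $\langle c,y\rangle=0$ generate $G_c$, and these two groups generate $G_{\bar c}$. So $V_q$ is a sum of algebraic representations. The last claim holds because $(t_y^m-1)^n \neq 0$ on $\Sym^n H_\bC$.
\end{proof}

\subsection{Hochschild homology}
The module $R(1)$ has two further commuting actions of $R$, by gluing along the top edge and along the inner circle. Let $R(1)^\zeta$ be this bimodule, with the inner action of a surface of genus $h$ multiplied by $\zeta^h$.

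\begin{defn}
Let $\zeta=\omega^2$. The $R$-module $X_m$ is the Hochschild complex of $R$ with coefficients in $R(1)^\zeta$, with the genus raised by one.
\end{defn}

\begin{prop}\label{prop:Comparison}
There is a map of $R$-modules $X_m \to \prod_n \Omega_m^n$. For $g \geq 4$, neither its cone nor that of $\Omega_m \to \prod_n \Omega_m^n$ has homology in degrees $d \leq g-2$.
\end{prop}
\begin{proof}
Let $Y_m=\bigoplus_g C_*(\Gamma;\bigoplus_c L_c)$, the inner sum being over all primitive $c \in H$. Resolve each $L_c$ by the chains on $\cA(c)$. Over a simplex the line $L_c$ has the invariant generator $\xi \mapsto \omega^{w_\xi(\gamma)}$, where $\gamma$ is parallel to the inner boundary of the main piece. So the $p$-simplices, degenerate ones included, contribute $R(1) \otimes R^{\otimes p}$. The face maps glue a strip to an adjacent strip or to the main piece. Gluing a strip of genus $h$ to the inner boundary changes $w_\xi(\gamma)$ by $2h$, if the arcs are suitably oriented. Thus the resolution is $X_m$. By Proposition \ref{prop:Homologous} the cone of $X_m \to Y_m$ has no homology for $d \leq g-2$.

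Define $Y_m \to \Omega^n_m$ by sending $f \in L_c$ to $f \otimes c^n$. By Shapiro's lemma, the induced map of Hochschild--Serre spectral sequences is
\begin{equation}\label{eq:E2}
H_p(G_c;V_q) \lra \prod_n H_p(G_{\bar c};V_q \otimes \Sym^n H_\bC).
\end{equation}
It is enough to show that for $p,q \leq g-2$ this is an isomorphism and only factors with $n \leq q$ are non-zero. By Lemma \ref{lem:Algebraic} we may replace $V_q$ by an irreducible representation $V$, of highest weight $(a_1,\ldots,a_g)$ say.

We use Borel's theorem, with the range given in \cite{Tshishiku}: in degrees $p<g$ a subgroup of finite index in $\Sp_{2g}(\bZ)$ has the stable homology of the symplectic groups, and has no homology with coefficients in a non-trivial irreducible algebraic representation. So the target of (\ref{eq:E2}) is $H_p(G_{\bar c})$ if $V$ is a symmetric power, and is zero otherwise.

The group $G_c$ is an extension of $\Sp_{2g-2}(\bZ)$ by a Heisenberg lattice, whose homology with coefficients in $V$ is that of its Lie algebra. By Kostant's theorem \cite{Kostant}, in degree $j \leq g-1$ this is the irreducible representation of highest weight $(a_1+1,\ldots,a_j+1,a_{j+2},\ldots,a_g)$. It is trivial only if $j=0$ and $V=\Sym^n H_\bC$, and then it is the quotient of $V$ given by pairing with $c^n$. So either both sides of (\ref{eq:E2}) vanish, or it is the isomorphism $H_p(\Sp_{2g-2}(\bZ)) \to H_p(G_{\bar c})$.
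\end{proof}

A module whose homology lies in a region $d \geq g-\mathrm{const}$ is killed by inverting $\lambda$. So $\cH(X_m)=\cH(\Omega_m)$ and $\cS(X_m)=\cS(\Omega_m)$.

\begin{cor}\label{cor:Range}
The group $\cS(\Omega_m)$ lies in excess $\geq -2$. If $m>2$ then $\sigma$ acts locally nilpotently on $H_*(X_m)$. Let $g \geq 5$, $d \leq g-3$ and $5d \leq 4g-9$. Then in bidegree $(g,d)$
\begin{enumerate}[(i)]
\item $H_*(\Omega_m/\sigma) \to \cS(\Omega_m)$ is an isomorphism, and
\item if $m>2$ then $H_*(\Omega_m) \to \cH(\Omega_m)$ is an isomorphism.
\end{enumerate}
\end{cor}
\begin{proof}
We may work with $X_m$ throughout. After base change to $\bC$ the top action is through the augmentation, so $X_m \otimes_R \bC$ is $(R(1) \otimes_R \bC)^\zeta \otimes_R \bC$ with the genus raised by one. By Corollary \ref{cor:Kunneth} the cells of $X_m$ have $d \geq g-1 \geq 0$. Theorem \ref{thm:GKRW} gives the first claim, and shows that $X_m/(\sigma,\lambda)$ has no homology for $5d \leq 4g-5$. This implies (i).

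By Harer stability the inner and outer actions of $\sigma$ agree on $H_*(R(1))[\sigma^{-1}]$. On the twisted Hochschild homology of this bimodule $(1-\zeta)\sigma$ therefore acts by zero, and if $\zeta \neq 1$ it also acts invertibly. So $H_*(X_m)[\sigma^{-1}]=0$ for $m>2$. Then $\sigma$ is locally nilpotent on $H_*(X_m/\lambda)$, and it is injective for $5d \leq 4g-6$. Hence $X_m/\lambda$ has no homology in that range, which implies (ii).
\end{proof}

\subsection{Framings}\label{sec:Framings}
Let $\bE$ be the completion of $\bC[\Fr]$ at the augmentation ideal of $\bC[H]$. It is a filtered $\Gamma$-module with graded pieces $\Sym^n H_\bC$.

\begin{prop}\label{prop:Completion}
If $2\cdot(g-1)!$ divides $r$, the diagonal map $\bC[\Fr] \to \bC[\Spin^r] \otimes \bE$ induces an isomorphism on $H_d(\Gamma;-)$ for $d \leq g-3$.
\end{prop}
\begin{proof}
The Torelli group acts on $\Fr$ by translations, so $M_q=H_q(\cI;\bC[\Fr])$ is a $\bC[H]$-module. Let $y$ be primitive. Given a simplex of $\cA'(y)$, the two curves parallel to the boundary of its main piece define a bounding pair map. This is central in the stabiliser of the simplex in $\cI$, and translates by $\pm 2hy$ with $1 \leq h<g$. Central elements act trivially on homology. So by Proposition \ref{prop:Homologous} the element $([ry]-1)^{q+1}$ annihilates $M_q$ for $q \leq g-2$.

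The kernel of $\bC[H] \to \bC[H/rH]$ thus acts nilpotently on these $M_q$. The completion of $\bC[H]$ at this ideal is flat, and tensoring with it takes $\bC[\Fr]$ to $\bC[\Spin^r] \otimes \bE$ and leaves $M_q$ unchanged. Now apply the Hochschild--Serre spectral sequence.
\end{proof}

The algebra $\bigoplus_g C_*(\Gamma;\bE)$ and its modules $\bigoplus_g C_*(\Gamma;\cL_m \otimes \bE)$ are filtered, with associated graded objects $\Omega_1$ and $\Omega_m$. The first differential
$$\delta \colon H_{g,d}(\Omega_m^n) \lra H_{g,d-1}(\Omega_m^{n+1})$$
is a derivation. It is the cap product with the class of the torsor $\Fr$ in $H^1(\Gamma;H)$.

\section{The secondary stable homology of oriented surfaces}\label{sec:Oriented}

Let $J=\{1,3,4,6,7,\ldots\}$ be the set of positive integers not congruent to $2$ modulo $3$. Let $K=\bC[\ell^{\pm 1}]$, with $\ell$ of bidegree $(3,2)$, act on the groups $\cH(M)$ and $\cS(M)$ by $\ell=\lambda$. The aim of this section is the following.

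\begin{thm}\label{thm:Oriented}
There are classes $q_j \in H_*(R)$ of excess $2j$, for $j \in J$, such that
$$\cS=\cH/\sigma=K[q_j \mid j \in J] \qquad\text{and}\qquad \cS(\Omega_1)=\cS \otimes \Lambda[\delta q_j \mid j \in J].$$
\end{thm}

A bigraded $K$-module $V$ is determined by its series $P(V)=\sum_e (\dim_\bC V_e)\,z^e$, where $V_e$ is taken in any one bidegree of excess $e$. We write $\leq$ for coefficientwise inequality of series. We write $f \preceq f'$ if $f'-f$ is zero or has positive lowest coefficient; this makes $\bQ((z))$ an ordered field. Note that the excess has the parity of the homological degree, and that a suspension raises it by $3$.

\subsection{A residue field}
Put $R_K=R \otimes K$ and $L=R_K/(\sigma,\lambda-\ell)$, so that $H_*(L)=\cS$.

\begin{lem}\label{lem:Residue}
There is an $E_2$-map $R \to K$ sending $\lambda$ to $\ell$. As an $R_K$-module, $K$ is obtained from $L$ by attaching free modules on generators of excess $\geq 4$, finitely many in each excess.
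\end{lem}
\begin{proof}
By formality of the little discs operad \cite{Tamarkin} we may replace $R$ by a minimal quasi-free Gerstenhaber algebra. Its generators have $d \geq g-1$, so those of excess $\leq 0$ have bidegree $(1,0)$, $(2,1)$ or $(3,2)$. The first is $\sigma$. As $H_1(\Gamma_{2,1})=0$ there is none in bidegree $(2,1)$, and there is a generator $\rho$ with boundary $[\sigma,\sigma]$.

The underlying commutative algebra is free on a basis of Lie words, and a bracket adds $3$ to the excess. So its quotient by the ideal $(\sigma,\rho,[\sigma,\sigma])$, which is quasi-isomorphic to $R/\sigma$, lies in excess $\geq 0$. In excess zero it is polynomial on the generators of bidegree $(3,2)$. By minimality and Theorem \ref{thm:GKRW}(i) there is exactly one of these, namely $\lambda$, and no power of it is a boundary in the quotient. Thus killing all brackets and all other generators is a chain map $R \to \bC[\ell]$.

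The cone of $R/\sigma \to \bC[\ell]$ has its homology, and so its cells, in excess $\geq 4$. As $\lambda$ acts by zero on the cells of $\bC[\ell]$, these inject into the cells of $\bC$. The latter have $d \geq g$, so there are finitely many in each excess. Now tensor with $K$ and cone off $\lambda-\ell$.
\end{proof}

Put $Z(M)=H_*(M \otimes_R K)$. This functor is monoidal, and vanishes when $\cH(M)=0$. Put also $B=H_*(K \otimes_{R_K} K)$. As the bar construction of an augmented $E_2$-algebra, $B$ is a bialgebra. An element $a$ of the augmentation ideal of $H_*(R_K)$ has a suspension $[a] \in B$, which is primitive. By the lemma $P(B) \leq 1+z+z^3+O(z^4)$.

\subsection{Adding a boundary component}
Put $N=Z(R(1))$. Corollary \ref{cor:Kunneth} gives $Z(R(b))=N^{\otimes b}$. Gluing a disc, a pair of pants and a cylinder to inner circles defines a counit $\varepsilon \colon N \to K$, a coproduct $\Delta \colon N \to N \otimes N$ and a pairing $\beta \colon N \otimes N \to K$. Let $x \in N$ be the class of the annulus, so that $\varepsilon(x)=1$ and $\Delta x=x \otimes x$. The map $\alpha=\beta(x,-)=\beta(-,x)$ is induced by the map $R(1) \to R$ which attaches a band from the inner circle to the top edge.

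After base change to $K$ the top action on $R(1)$ is through the augmentation. So
\begin{equation}\label{eq:ZX}
Z(X_m)=H_*(N^\zeta \otimes_{R_K} K), \quad \text{with the excess lowered by $2$},
\end{equation}
where $N$ now denotes the $R_K$-module $R(1) \otimes_R K$ with its inner action.

\begin{prop}\label{prop:N}
The $K$-module $N$ has a basis $x,u$, where $u$ has excess $2$ and $\alpha(u)=1$. The inner action of $\sigma$ sends $u$ to $2x$.
\end{prop}
\begin{proof}
The cells of $R(1)$ have $d \geq g$. There is none in bidegree $(1,1)$, because $H_1(\Gamma_{1,2})$ is spanned by a non-separating twist and the inner boundary twist. So $N$ is spanned by $x$ in excess $\leq 1$.

By Proposition \ref{prop:Comparison} the map $Z(X_1) \to Z(\Omega_1^0)=K$ is onto. By (\ref{eq:ZX}) and Lemma \ref{lem:Residue}, every class of excess zero in $Z(X_1)$ comes from the $0$-simplices $N$, and on these the map is $\alpha$. This provides $u$. For degree reasons $\beta(u,-)=\varepsilon$ and $\Delta u=u \otimes x+x \otimes u$.

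The operations $(\beta \otimes 1)(1 \otimes \Delta)$ and $(1 \otimes \beta)(\Delta \otimes 1)$ agree, since both glue a pair of pants to two inner circles. Call this operation $\nabla$. For any $v \in N$ we get
$$v=\nabla(u \otimes v)=\alpha(v)u+\varepsilon(v)x,$$
so $x$ and $u$ span. The inner action of $\sigma$ is $\nabla\Delta$, which sends $u$ to $2x$.
\end{proof}

The next argument relates symmetric powers to marked points, as in Looijenga's stable calculation \cite{Looijenga}.

\begin{prop}\label{prop:Sym}
The product $Z(\Omega_1^1)^{\otimes n} \to Z(\Omega_1^n)$ is onto, and
$$\sum_n P(Z(\Omega_1^n))\,t^n=\prod_{j \in J}(1+tz^{2j-3}).$$
\end{prop}
\begin{proof}
The functionals $\varepsilon\sigma^{i_1} \otimes \cdots \otimes \varepsilon\sigma^{i_n}$ separate the points of $N^{\otimes n}$. So renumbering inner circles acts on $Z(R(n))=N^{\otimes n}$ by permuting the factors. Let $F(n)$ be the homotopy orbits of $R(n)$ by the rotations of the inner circles. Its spectral sequence is concentrated in even degrees. Hence the sign-isotypic part of $Z(F(n))$ has the series of $\Lambda^n(N \otimes H_*(BS^1))$. We also have $Z(F(n))=Z(F(1))^{\otimes n}$.

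Now $F(n)$ is the homology of the mapping class groups with coefficients in the chains on the ordered configuration space of $\Sigma_{g,1}$. The inclusion of this space in $(\Sigma_{g,1})^n$ is an equivalence on sign-isotypic parts, by Poincar\'e duality and the fact that each point of the complement is fixed by a transposition. A base point on the boundary splits $C_*(\Sigma_{g,1})$ as $\bC \oplus H_\bC[1]$. So the sign part of $F(n)$ is $\Omega_1^n[n] \oplus \Omega_1^{n-1}[n-1]$, compatibly with products. This proves the first claim. The second follows from $P(N \otimes H_*(BS^1))=1+\sum_{j \in J}z^{2j}$.
\end{proof}

\begin{cor}\label{cor:Bound}
The classes $[\sigma]$ and $[\lambda-\ell]$ are non-zero, and
$$P(B) \preceq (1+z)(1+z^3)\prod_{j \in J}(1+z^{2j+3}).$$
\end{cor}
\begin{proof}
The class $x$ defines a map of $R_K$-modules $K \to N$. Its cone has one-dimensional homology, on which $\lambda=\ell$, as we see by applying $\alpha$. By Lemma \ref{lem:Residue} there is no obstruction to identifying this cone with a shift of $K$. So $N$ is a self-extension of $K$, classified by a functional on $B_1$. This functional is non-zero on $[\sigma]$ because $\sigma u \neq 0$. The self-extension $K[\lambda]/(\lambda-\ell)^2$ detects $[\lambda-\ell]$ in the same way.

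By (\ref{eq:ZX}) there is a long exact sequence for $Z(X_1)$, whose connecting map $\partial \colon B \to B$ lowers excess by one. Its square is given by a functional on $B_2=0$, so vanishes. Put $I=P(\operatorname{im}\partial)$. Then $(1+z)I \leq P(B)$, and
$$P(Z(X_1))=(1+z^{-2})P(B)-(z+z^{-2})I \succeq \Big(1+z^{-2}-\frac{z+z^{-2}}{1+z}\Big)P(B)=z^{-1}P(B).$$
The left-hand side is $\prod_{j \in J}(1+z^{2j-3})$ by Propositions \ref{prop:Comparison} and \ref{prop:Sym}. Finally, $J$ is the disjoint union of $\{1,3\}$ and $J+3$.
\end{proof}

\subsection{Tautological relations}
Let $p_j$, for $j \in J$, be a variable of weight $j$, and write $\partial_j=\partial/\partial p_j$. The \emph{order} of an element of $\bC[[\mathbf p]]$ is its lowest weight. Put
$$\mathsf A=\sum_{i \geq 0}\frac{(6i)!}{(3i)!(2i)!}t^i, \qquad \mathsf B=\sum_{i \geq 0}\frac{6i+1}{6i-1}\cdot\frac{(6i)!}{(3i)!(2i)!}t^i,$$
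$$\Psi=(1+p_3t+p_6t^2+\cdots)\mathsf A+(p_1+p_4t+\cdots)\mathsf B.$$
Write $\log\Psi=\sum_i c_i(\mathbf p)t^i$ and $\gamma=\sum_{i \geq 1}c_i\kappa_i$. Let $\psi$ be the Euler class of the vertical cotangent bundle of the universal closed surface.

\begin{thm}[\cite{PP, PPZ}]\label{thm:FZ}
Let $g \geq 2$, and consider the parts of cohomological degree $2k$ and weight $l$.
\begin{enumerate}[(i)]
\item That of $(1-p_1)^{2-2g}e^{-\gamma}$ vanishes on $\cM^+(\Sigma_g)$ if $3k-g-l$ is positive and odd.
\item That of $(1-p_1)^{2-2g}e^{-\gamma}\sum_{i \geq 0}(\partial_jc_i)\psi^i$ vanishes on the universal surface if $3k-g-l-j$ is positive and odd.
\end{enumerate}
\end{thm}

These are the Faber--Zagier relations, and the restriction to smooth curves of Pixton's relations \cite[\S 2.2]{Pixton} with one marked point and $a_1=j$.

For $i \geq 1$ the class $\psi^i$ has a component $\mu_i \in H^{2i-1}(\Gamma;H_\bC^*)$. The classes $\kappa_i$ and $\mu_i$ are additive under boundary connected sum. Up to sign, $\mu_1$ is the class of the torsor $\Fr$, and the intersection form contracts $\mu_1\mu_i$ to $\kappa_i$ \cite{KM}. Define maps to $\bC[[\mathbf p]]$ by
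$$\phi(y)=\langle e^{-\gamma},y\rangle \ \text{ on } H_*(R), \qquad \phi_j(v)=\Big\langle e^{-\gamma}\sum_{i \geq 1}(\partial_jc_i)\mu_i,\,v\Big\rangle \ \text{ on } H_*(\Omega_1^1).$$
Then $\phi$ is a ring homomorphism with $\phi(\sigma)=1$, and
$$\phi_j(yv)=\phi(y)\phi_j(v), \qquad \phi_j(\delta y)=\pm\partial_j\phi(y).$$
As $c_1(0)=60$, we may scale $\lambda$ so that $\phi(\lambda)$ has constant term $1$. So these maps extend to $\cH$ and $\cH(\Omega_1^1)$.

Apply Theorem \ref{thm:FZ} in genus $g$ or in genus $g+1$, according to parity, to the term of lowest weight. This shows that
\begin{equation}\label{eq:Order}
\phi \text{ has order} \geq l \text{ on } \cH_{2l}, \qquad \phi_j \text{ has order} \geq l-j \text{ on } \cH(\Omega_1^1)_{2l-3}.
\end{equation}

\begin{lem}\label{lem:Dense}
For each $j \in J$ there is a homogeneous $y \in H_*(R)$ of even degree such that $\phi(y)-p_j$ has order $>j$.
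\end{lem}
\begin{proof}
The $\kappa_i$ are stably algebraically independent, so each $c_i$ is a value of $\phi$. It is thus enough to show that the series $c_i/c_1^i$ generate a dense subalgebra of $\bC[[\mathbf p]]$. If they do not, some non-zero finite combination $v$ of the $\partial_j$ annihilates them all at $\mathbf p=0$. Then $v(c_i)=i\,a\,c_i(0)$ for all $i \geq 1$ and some constant $a$. In other words,
$$f+f'\,\mathsf B/\mathsf A=a\,t\,\mathsf A'/\mathsf A+\text{constant}$$
for polynomials $f$ and $f'$ in $t$, not both zero, with $f(0)=0$. Comparing coefficients shows that $\mathsf B/\mathsf A=-1+144t+864t^2\,\mathsf A'/\mathsf A$. As $\mathsf A$ diverges, $\mathsf A'/\mathsf A$ is not a rational function. Hence $864\,t f'=a$, so $a=0$ and $f'=0$, and then $f=0$. This is a contradiction.
\end{proof}

\subsection{The calculation}

\begin{proof}[Proof of Theorem \ref{thm:Oriented}, first part]
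We prove the following by induction on $n \geq 1$. There are classes $q_j \in H_*(R)$ of excess $2j$, for all $j \in J$ with $2j<n$, such that $\phi(q_j)-p_j$ has order $>j$, each $[q_j] \in B$ is non-zero, and $K[q_j] \to \cS$ is onto in excess $<n$. The case $n=1$ is Theorem \ref{thm:GKRW}(i).

By (\ref{eq:Order}) the map $K[q_j] \to \cH/\sigma \subset \cS$ is injective. Let $C$ be the cokernel of $K[q_j] \to \cS$ in excess $n$, and put $Q=L/(q_j \mid 2j<n)$. Coning off the $q_j$ one at a time shows that $H_*(Q)$ is $K$ in excess zero, is $C$ in excess $n$, and otherwise vanishes below excess $n$. Multiplying null-homotopies gives a map $Q \to K$. Its fibre $F$ has lowest homology $C$, in excess $n$.

Multiplication by $\sigma$ on $R/\sigma$ is null, since $H_{1,0}(R/\sigma)=H_{2,1}(R/\sigma)=0$. So $\sigma$ acts by zero on $H_*(F) \subset H_*(Q)$. Also $\lambda-\ell$ acts by zero on $C$. By Lemma \ref{lem:Residue}, $F \otimes_{R_K} K$ therefore has lowest homology $C$ as well.

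The map $H_*(Q \otimes_{R_K} K) \to B$ sends a basis to the ordered products of distinct elements among $[\sigma]$, $[\lambda-\ell]$ and the $[q_j]$. These are linearly independent primitives, so their products are independent, as one sees by applying the iterated coproduct. Hence
$$P(B)=(1+z)(1+z^3)\prod_{2j<n}(1+z^{2j+3})+(\dim C)\,z^{n+3}+O(z^{n+4}).$$
By Corollary \ref{cor:Bound}, $C=0$ unless $n=2j$ with $j \in J$, and in that case $\dim C \leq 1$.

In that case take $y$ as in Lemma \ref{lem:Dense}. By (\ref{eq:Order}) its excess is at most $n$. If it is less than $n$, write $y=f+\sigma y'$ in $\cH$, with $f$ a polynomial in the $q_i$. Comparing orders shows that $f=0$, so we may replace $y$ by $y'$. Repeating this, and multiplying by a power of $\lambda$, gives a class $q_j \in H_*(R)$ of excess $n$ with the required leading term. It is non-zero in $C$, so spans $C$. The connecting map for $F \to Q \to K$ sends $[q_j]$ to this generator of $C$, so $[q_j] \neq 0$. This completes the induction.
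\end{proof}

It follows that $\sigma$ is injective on $\cH$, and that $K \simeq L/(q_j \mid j \in J)$. So $Z(M)$ is obtained from $\cS(M)$ by coning off the $q_j$. Suppose that $\cS(M)$ is bounded below in excess. Then the long exact sequences show:
\begin{enumerate}[(a)]
\item $P(\cS(M)) \leq P(\cS)P(Z(M))$, and the two sides have the same lowest term;
\item if $Z(M)$ is concentrated in one parity then so is $\cS(M)$, and it is a free $\cS$-module on any lift of a basis of $Z(M)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:Oriented}, second part]
Suppose that $\sum_j f_j\,\delta q_j$ is divisible by $\sigma$ in $\cH(\Omega_1^1)_{2l-3}$, where $f_j \in K[q_j \mid j \in J]$. Apply $\phi_i$ and take the part of weight $l-i$. By (\ref{eq:Order}) this gives $f_i=0$. So the $\delta q_j$ span a free submodule of $\cS(\Omega_1^1)$. By (a) and Proposition \ref{prop:Sym} this submodule is everything, so the $\delta q_j$ give a basis of $Z(\Omega_1^1)$. They anticommute, so by Proposition \ref{prop:Sym} their exterior products give a basis of $Z(\Omega_1^n)$. Now apply (b).
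\end{proof}

\section{The homology of the framed and $r$-Spin moduli spaces}\label{sec:Proofs}

\subsection{The twisted summands}
Let $\cS'=K[q_3,q_6,\ldots]$ and $\Lambda'=\Lambda[\delta q_3,\delta q_6,\ldots]$. A class of excess $2j$ has genus congruent to $-j$ modulo $3$, so these are the generators of genus divisible by $3$.

\begin{thm}\label{thm:Twisted}
If $m \nmid 6$ then $\cH(\Omega_m)=0$. There is a class $e \in \cH(\Omega_3^0)$ of excess zero such that $\cH(\Omega_3)$ is a free $\cS' \otimes \Lambda'$-module on $e$ and $\sigma e$.
\end{thm}

We use superscripts $L$ and $R$ for the outer and the untwisted inner action on $R(1)$. We begin with an upper bound.

\begin{lem}\label{lem:Upper}
We have $P(\cH(X_3)) \leq (1+z^{-2})P(\cS')P(\Lambda')$, and $\cH(X_3)_{-2}$ is spanned by the image of $x$.
\end{lem}
\begin{proof}
Let $\widehat M=\operatorname{holim}_n (R(1)/\sigma^n)[\lambda^{-1}]$ and $D=H_*(\widehat M)$, and let $\widehat\cH$ be the $\sigma$-adic completion of $\cH$. By Proposition \ref{prop:N} and (b), $D$ is a free $\widehat\cH$-module on $x$ and a lift of $u$. The map $\alpha \colon D \to \widehat\cH$ is a map of bimodules with $\alpha(x)=\sigma$, and we may arrange that $\alpha(u)=1$. Its kernel is free on $y=x-\sigma^L u$. On the kernel the inner action has the form $a^Ry=\iota(a)^Ly$. As $y \equiv x$ modulo $\sigma$, we have $\iota(a) \equiv a$ modulo $\sigma$. From $\sigma^Rx=\sigma^Lx$ and $\sigma^Ru \equiv 2x$ we get
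$$\iota(\sigma)=-\sigma+O(\sigma^2).$$
Thus $D$ is an extension of two bimodules of rank one. On each of them $\sigma^L-\zeta\sigma^R$ is a unit multiple of $\sigma^L$, because $\zeta \neq \pm 1$.

In particular $\sigma^L-\zeta\sigma^R$ is invertible on $D[\sigma^{-1}]$, as it is on $\cH(R(1))[\sigma^{-1}]$. So it is invertible on the homology of the cone of $R(1)[\lambda^{-1}] \to \widehat M$, and this cone has no twisted Hochschild homology. There is therefore a spectral sequence from $HH_*(\cH;D^\zeta)$ to $\cH(X_3)$, with a shift in excess by $-2$.

Consider the Koszul complex over $\cH \otimes \cH$ on the elements $a \otimes 1-1 \otimes a$, where $a$ runs through $\sigma$, $\lambda$ and the $q_j$. By Theorem \ref{thm:Oriented} its map to $\cH$ is an equivalence modulo $\sigma \otimes 1$. The cone of this map contributes nothing after tensoring with $D^\zeta$, again because $\sigma^L-\zeta\sigma^R$ is invertible on $D[\sigma^{-1}]$. So $HH_*(\cH;D^\zeta)$ is Koszul homology.

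On each bimodule of rank one, the elements attached to $\sigma$ and to the $q_j$ with $j \equiv 1$ mod $3$ form a regular sequence with quotient $\cS'$. The elements attached to $\lambda,q_3,q_6,\ldots$ act by zero on this quotient. They contribute exterior generators of excess $3,9,15,\ldots$, and these are also the excesses of the generators of $\Lambda'$. After the shift $u$ has excess $0$ and $y$ has excess $-2$, which gives the bound.

In excess $-2$ only $y \in HH_0$ contributes. There $\sigma^Lu=\zeta\sigma^Ru=\zeta(\sigma^Lu+2y)$, so $x=\frac{1+\zeta}{1-\zeta}\,y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Twisted}]
The module $\cS(R(1))$ is an extension of two copies of $\cS$, on each of which $\lambda^L=\lambda^R$. If $m \nmid 6$ then $\zeta^3 \neq 1$, so $\lambda^L-\zeta^3\lambda^R$ is invertible on it. Then $\cS(X_m)=0$. As $\sigma$ is locally nilpotent, $\cH(X_m)=0$ too.

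Now let $m=3$. The automorphism $\zeta^{\mathrm{genus}}$ of $R$ preserves the map to $K$, so $Z(X_3) \cong Z(X_1)$ by (\ref{eq:ZX}). By (a), $\cS(X_3)$ therefore begins in excess $-1$. By Lemma \ref{lem:Upper}, $\cH(X_3)$ vanishes in excess $-1$, in excess $2$, and below excess $-2$. The long exact sequence for $X_3/\sigma$ now shows that $\cH(X_3)_{-2}$ is non-zero and is spanned by $\sigma e$, where $e$ spans $\cH(X_3)_0$.

The group $\cH(X_3)_{-2}$ is also spanned by the image of $x$, which has genus one and degree zero. For $n>0$ we have $H_0(\Gamma_{1,1};\cL_3 \otimes \Sym^nH_\bC)=0$. So $\sigma e$, and hence $e$, lies in the summand $\cH(\Omega_3^0)$.

By Lemma \ref{lem:Upper} it remains to show that $fe$ and $f\sigma e$ are non-zero for each non-zero homogeneous $f \in \cS' \otimes \Lambda'$. (The two families have different genus modulo $3$.) Cap product with $\kappa_i$, and cap product with $\mu_i$ followed by contraction, are derivations of $H_*(\Omega_1)$ and of its module $H_*(\Omega_3)$. They lower the excess by $6i$ and $6i-3$, which are the excesses of $q_{3i}$ and $\delta q_{3i}$.

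The vector field $\partial_{3i}+\sum_j p_j\partial_{j+3i}$ sends $\Psi$ to $t^i\Psi$, and so sends $\gamma$ to $\kappa_i$. Hence $\phi(\kappa_i \cap q_{3i})$ has constant term $-1$. Thus $\kappa_i \cap q_{3i}=\pm\mu_i \cap \delta q_{3i}$ is a unit of $K$ modulo $\sigma$. As $\cH(X_3)_2=0$, it acts on $e$ as this unit.

Let $s$ be the variable of greatest excess occurring in $f$, and apply the corresponding derivation. It kills $e$ and $\sigma e$. It sends $\lambda$ and the other variables of $f$ to classes of excess $\leq -3$, which annihilate $e$. So it sends $fe$ to a unit multiple of $(\partial f/\partial s)e$, and likewise for $f\sigma e$. Repeating this, we arrive at a non-zero multiple of $e$ or of $\sigma e$.
\end{proof}

The last step also shows that cap product pairs $\bC[\kappa_1,\kappa_2,\ldots]$ perfectly with $\cS'e$ and with $\cS'\sigma e$. Up to powers of $\lambda$, the class $e$ has bidegree $(3k,2k)$ and $\sigma e$ has bidegree $(3k+1,2k)$. So Corollary \ref{cor:Range} gives the following.

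\begin{cor}\label{cor:L3}
Let $g \geq 5$. In degrees $d \leq g-3$ with $5d \leq 4g-9$, the module $H^*(\Gamma_{g,1};\cL_3)$ is zero if $g \equiv 2$ mod $3$. Otherwise it is free over $\bC[\kappa_1,\kappa_2,\ldots]$ on one class of degree $2\lfloor g/3\rfloor$. In the same range $H^d(\Gamma_{g,1};\cL_3 \otimes H_\bC)=0$ for $d \leq 2\lfloor g/3\rfloor$.
\end{cor}

We can now treat each path component separately.

\begin{lem}\label{lem:Orbits}
Let $O \subset \Spin^r$ be an orbit and $r'=\gcd(r,3)$. In the range of Corollary \ref{cor:L3}, for every $n$ the map
$$H_d(\Gamma;\bC[O] \otimes \Sym^nH_\bC) \lra H_d(\Gamma;\bC[\Spin^{r'}] \otimes \Sym^nH_\bC)$$
is an isomorphism.
\end{lem}
\begin{proof}
It is onto, by transfer, since $\Spin^{r'}$ is a single orbit. Sum the dimensions of the source over all $n$ and all orbits. By (\ref{eq:Fourier}) and Proposition \ref{prop:Comparison} the result is $\sum_{m \mid r}\dim H_{g,d}(X_m)$, which is finite. By Theorem \ref{thm:Twisted} and Corollary \ref{cor:Range} only the divisors of $6$ contribute. As $X_m$ depends only on $\zeta=\omega^2$, we may take $X_2=X_1$ and $X_6=X_3$. So the sum is $\gcd(r,2)\sum_{m \mid r'}\dim H_{g,d}(X_m)$. This is also the total dimension of the targets, as there are $\gcd(r,2)$ orbits.
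\end{proof}

\subsection{$r$-Spin surfaces}

\begin{proof}[Proof of Theorem \ref{thm:Spin}]
The decomposition $\bC[\Spin^3]=\bC \oplus \cL_3$ is defined over $\bQ$. So the case $F=\Sigma_{g,1}$ follows from Lemma \ref{lem:Orbits} and Corollary \ref{cor:L3}.

If $r \mid 2g-2$ then $\Spin^r$ is also the set of $r$-Spin structures on $\Sigma_g$, and the moduli space has the rational cohomology of its homotopy quotient by $\Gamma_g$ \cite[\S 2]{RW}. Let $\Gamma_g^1$ be the mapping class group with a marked point and $\pi \colon \Gamma_g^1 \to \Gamma_g$ the projection. For any $\bC[\Gamma_g]$-module $V$ there is a Gysin sequence
$$H^{d-2}(\Gamma_g^1;V) \overset{\psi}\lra H^d(\Gamma_g^1;V) \lra H^d(\Gamma_{g,1};V) \lra H^{d-1}(\Gamma_g^1;V),$$
and $\pi_!(\psi \cdot \pi^*v)=(2g-2)v$. So if $H^*(\Gamma_{g,1};V)$ vanishes up to some degree then so does $H^*(\Gamma_g;V)$. This applies to the kernel of $\bC[O] \to \bC[\Spin^{r'}]$, and it only remains to treat $\cL_3$ when $3 \mid r$. In that case $g=3k+1$.

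By Corollary \ref{cor:L3} and the Gysin sequence, $H^*(\Gamma_g^1;\cL_3)$ is in our range free over $\bC[\psi,\kappa_1,\kappa_2,\ldots]$ on a class $W$ of degree $2k$. The groups $H^{2k-1}(\Gamma_g;\cL_3 \otimes H_\bC)$ and $H^{2k-2}(\Gamma_g;\cL_3)$ vanish by the previous paragraph, so $W$ is pulled back from $\Gamma_g$. The $\kappa$-monomials times $W$ are then independent in $H^*(\Gamma_g;\cL_3)$. They span it, by the formula for $\pi_!(\psi \cdot \pi^*v)$.
\end{proof}

\subsection{Framed surfaces}

\begin{proof}[Proof of Theorem \ref{thm:Framed}]
We may assume that $d \geq 1$. Take $r$ divisible by $6\cdot(g-1)!$, and let $O \subset \Spin^r$ be the orbit of $\xi$. The isomorphism of Proposition \ref{prop:Completion} respects the Arf invariant, so $H_d(\Gamma^{\fr}(\Sigma_{g,1};\xi))=H_d(\Gamma;\bC[O] \otimes \bE)$.

We use the spectral sequences of \S\ref{sec:Framings}. They converge, because $\Gamma$ is of type $FP_\infty$ and only finitely many $\Sym^nH_\bC$ contribute in each relevant degree. Lemma \ref{lem:Orbits} gives
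\begin{equation}\label{eq:Split}
H_d(\Gamma^{\fr}(\Sigma_{g,1};\xi)) \cong H_d(\Gamma_{g,1};\bE) \oplus H_d(\Gamma_{g,1};\cL_3 \otimes \bE).
\end{equation}

For the second summand, Corollary \ref{cor:Range} and Theorem \ref{thm:Twisted} identify the $E^1$-page, in degrees $\leq d+1$, with $\cS' \otimes \Lambda' \otimes \{e,\sigma e\}$. The classes $\delta e$ and $(\delta\lambda)e$ have excess $-3$, so vanish. The first differential is therefore the de Rham differential of $\cS'$ over $K$. By the Poincar\'e lemma only $K\{e,\sigma e\}$ survives. This gives the classes in (iii).

For the first summand, write $E_g=C_*(\Gamma_{g,1};\bE)$. Boundary connected sum with a fixed framed torus gives filtered maps $E_{h-1} \to E_h$, which induce $\sigma$ on associated graded objects. So there is a spectral sequence from the genus $h$ part of $H_*(\Omega_1/\sigma)$ to $H_*(E_h,E_{h-1})$. It is a module over the spectral sequence of $\bigoplus_g E_g$.

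Let $h>g$. Since $5d \leq 4g-20$, Corollary \ref{cor:Range} and Theorem \ref{thm:Oriented} identify the $E^1$-page, in degrees $\leq d+3$, with $K[q_j] \otimes \Lambda[\delta q_j]$. The class $\delta\lambda$ has excess $-3$, so is zero there, and the first differential is again the de Rham differential over $K$. Thus for $i \leq d+2$ the group $H_i(E_h,E_{h-1})$ is one-dimensional if $(h,i)=(3k,2k)$ for some $k$, and is zero otherwise.

For large $h$ the group $\Gamma^{\fr}(\Sigma_{h,1};\xi')$ has no rational homology in degrees $d$ and $d+1$ \cite[\S 3]{RW}. By (\ref{eq:Split}) neither does $E_h$, so $H_d(E_g) \cong H_{d+1}(E_h,E_g)$. Filter the latter by genus. The successive quotients have only even homology in degrees $\leq d+2$. So $H_d(E_g)$ is one-dimensional if $d+1=2k$ with $3k>g$, and is zero otherwise. This gives the classes in (ii).
\end{proof}

\end{document}
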